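\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\hk}{\mathbin{\lrcorner}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Div}{div}

\title{Steady Laplacian solitons on ALC and AC $G_2$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

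\begin{document}

\begin{abstract}
We show that every circle-invariant asymptotically locally conical $G_2$-holonomy metric deforms to a one-parameter family of complete steady solitons of the Laplacian flow, which are neither torsion-free nor gradient. This gives steady solitons with quadratic curvature decay on infinitely many simply connected $7$-manifolds. The same construction gives infinitely many families with Euclidean volume growth. Without assuming any symmetry, we also prove that an asymptotically conical steady soliton is torsion-free exactly when a class in the second cohomology of its link vanishes, and we determine which classes occur on each asymptotically conical $G_2$-manifold.
\end{abstract}

\maketitle

\section{Introduction}

The Laplacian flow $\partial_t\varphi=\Delta_\varphi\varphi$ of closed $G_2$-structures was introduced by Bryant \cite{Bry06} as a way of finding metrics with holonomy $G_2$. Its slowly forming singularities are modelled on eternal solutions, the simplest of which move only by diffeomorphisms. A closed $G_2$-structure $\varphi$ on a $7$-manifold $M$ generates such a solution if it is a \emph{steady Laplacian soliton}, that is, if
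\begin{equation}\label{eq:soliton}
\Delta_\varphi\varphi=\Lie_V\varphi
\end{equation}
for some vector field $V$. We call the soliton \emph{non-trivial} if $\varphi$ is not torsion-free, and \emph{gradient} if $V$ can be chosen to be a gradient.

Local solutions of \eqref{eq:soliton} are plentiful \cite{Bry23}, while compact ones are trivial \cite{Lin13}, so the problem is to find complete non-compact solutions. There are homogeneous examples on solvable Lie groups \cite{Lau17,FR20}, which have constant negative scalar curvature, and Ball \cite{Bal23} found inhomogeneous gradient examples on certain cylinders $\R\times N^6$. The work closest to ours is that of Haskins--Nordstr\"om \cite{HN21}, who classified the complete steady solitons of cohomogeneity one under $\SU(3)$ or $\mathrm{Sp}(2)$. They found that the Bryant--Salamon metric \cite{BS89} on $\Lambda^2_-\CP^2$ deforms to a one-parameter family of non-trivial asymptotically conical (AC) steady solitons, whereas every invariant steady soliton on $\Lambda^2_-S^4$ is trivial. For AC shrinking and expanding solitons, see \cite{HKP22,HJN25}.

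All of these examples come from a reduction of \eqref{eq:soliton} to algebra or to an ODE, and \cite[\S1.2]{HN21} points out that no general analytic method for producing global solitons is available. To our knowledge, $\Lambda^2_-\CP^2$ has remained the only manifold known to carry a non-trivial complete steady soliton whose curvature decays at infinity. The ODE analysis also leaves open whether the non-existence on $\Lambda^2_-S^4$ is an effect of the symmetry imposed.

\subsection*{Main results and plan of the paper}
We give an analytic construction of complete steady solitons, by deforming torsion-free $G_2$-structures. It applies whenever the end of $M$ is an invariant torus bundle over a cone. We describe these ends in \S\ref{sec:G2}. They include the circle-invariant \emph{asymptotically locally conical} (ALC) ends, for which the fibre is a circle of finite length.

In \S\ref{sec:solitons}, we show that suitable closed harmonic $3$-forms integrate to families of solitons, with no obstruction. This is Theorem \ref{thm:main}. If $X$ generates a circle action on $(M,\varphi)$, then $*(X^\flat\wedge\varphi)$ is such a form, and the first-order torsion of the resulting family is the curvature $dX^\flat$ of an abelian $G_2$-instanton. This leads to our first result.

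\begin{thmx}\label{thm:A}
Let $(M,\varphi)$ be a circle-invariant ALC manifold with holonomy $G_2$, and let $X$ generate the circle action. Then there is a family $\varphi_s$, $|s|<s_0$, of complete steady Laplacian solitons on $M$, with $\varphi_0=\varphi$ and torsion $s\,dX^\flat+O(s^2)$. Each $\varphi_s$ induces an ALC metric with the same asymptotic cone as $\varphi$, and so has quadratic curvature decay. For $s\neq0$, it is non-trivial and not gradient.
\end{thmx}

By the work of Foscolo--Haskins--Nordstr\"om \cite{FHN21a}, the theorem applies to infinitely many diffeomorphism types of simply connected $7$-manifolds. It also applies to the cohomogeneity one ALC families of \cite{Bog13,FHN21b}, for example on $S^3\times\R^4$. The symmetry hypothesis is a natural one, since every ALC $G_2$-manifold of cyclic type has a circle symmetry \cite[Theorem B]{FHN26}.

A second source of harmonic $3$-forms is the second cohomology at infinity. It gives solitons which are non-collapsed at all scales, as one would expect of a singularity model.

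\begin{thmx}\label{thm:B}
Let $B$ be an AC Calabi--Yau $3$-fold with link $\Sigma$, such that the restriction $H^2(B;\R)\to H^2(\Sigma;\R)$ is non-zero. Then the product $G_2$-structure on $\R\times B$ deforms to non-trivial complete steady Laplacian solitons of bounded curvature, whose metrics are uniformly equivalent to the product metric. If $B$ is $K_{\CP^1\times\CP^1}$ with Calabi's metric, these solitons can be chosen to be gradient.
\end{thmx}

Again infinitely many diffeomorphism types occur, see Remark \ref{rem:small}.

\subsection*{Asymptotically conical solitons}
In \S\ref{sec:AC}, we show that the cohomological condition is also necessary in the AC case. An AC steady soliton is one for which $(\varphi,V)$ converges to $(\varphi_C,0)$ at a polynomial rate, where $\varphi_C$ is a torsion-free cone with smooth link $\Sigma$. Writing $\tau$ for the torsion, the $2$-form $\tau-V\hk\varphi$ is closed, and we call its class in $H^2(\Sigma;\R)$ the \emph{charge} of the soliton.

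\begin{thmx}\label{thm:C}\
\begin{enumerate}[\upshape(i)]
\item An AC steady Laplacian soliton is torsion-free if and only if its charge vanishes.
\item If $M$ carries a torsion-free $G_2$-structure asymptotic to $\varphi_C$, then the charges of the AC steady solitons on $M$ with cone $\varphi_C$ are exactly the classes in the image of $H^2(M;\R)\to H^2(\Sigma;\R)$.
\end{enumerate}
\end{thmx}

Thus the difference between $\Lambda^2_-\CP^2$ and $\Lambda^2_-S^4$ found in \cite{HN21} is topological, and persists without symmetry. Moreover, no non-trivial AC steady soliton, on any manifold, has link diffeomorphic to $S^6$, $S^3\times S^3$ or $\CP^3$, see Corollary \ref{cor:links}.

\section{$G_2$-structures}\label{sec:G2}

We follow the conventions of \cite{Bry06}, where the facts recalled here can be found. Manifolds are connected, and cohomology has real coefficients. A $G_2$-structure $\varphi$ determines a metric $g$ and a $4$-form $\psi=*\varphi$. We have $*^2=1$ and $d^*=(-1)^p*d*$ on $p$-forms, and we write $\Delta=dd^*+d^*d$. The $2$-forms split into the two types
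\[
\Omega^2_7=\{Y\hk\varphi\}=\{\beta:*(\beta\wedge\varphi)=2\beta\},\qquad
\Omega^2_{14}=\{\beta:\beta\wedge\psi=0\}=\{\beta:*(\beta\wedge\varphi)=-\beta\},
\]
the second of which corresponds to $\mathfrak g_2\subset\mathfrak{so}(7)$. For any vector field $Y$,
\begin{equation}\label{eq:ids}
*(Y\hk\varphi)=Y^\flat\wedge\psi,\qquad (Y\hk\varphi)\wedge\psi=3*Y^\flat,\qquad *(Y^\flat\wedge\varphi)=-Y\hk\psi .
\end{equation}
Every $3$-form $\sigma$ decomposes uniquely in terms of a function $f$, a $1$-form $\xi$ and a form $\sigma_{27}\in\Omega^3_{27}$. We write
\begin{equation}\label{eq:J}
\sigma=f\varphi+*(\xi\wedge\varphi)+\sigma_{27},\qquad J\sigma:=\tfrac43f\varphi+*(\xi\wedge\varphi)-\sigma_{27}.
\end{equation}
The derivative of the map $\Theta:\varphi\mapsto *_\varphi\varphi$ is $\sigma\mapsto *J\sigma$.

If $\varphi$ is closed, its \emph{torsion} $\tau:=d^*\varphi$ lies in $\Omega^2_{14}$, and
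\begin{equation}\label{eq:torsion}
d\psi=-*\tau,\qquad \Delta\varphi=d\tau .
\end{equation}
If $\tau=0$, then $\varphi$ is parallel, $g$ is Ricci-flat, and $\Delta$ commutes with the maps $\sigma\mapsto f$ and $\sigma\mapsto\xi$, and likewise with the decomposition of $2$-forms.

\subsection{Torus bundles over cones}
Let $T$ be a torus of dimension $0\le k\le4$, with an inner product on its Lie algebra $\ft$, and put $m=7-k$. Let $C=(0,\infty)\times\Sigma$ be the Riemannian cone over a closed manifold $(\Sigma,g_\Sigma)$ of dimension $m-1$. A principal $T$-bundle $N\to\Sigma$ with a connection $\theta$ determines a model metric
\[
g_\infty=dr^2+r^2g_\Sigma+|\theta|^2\qquad\text{on }(0,\infty)\times N .
\]

\begin{definition}\label{def:conical}
A complete Riemannian $7$-manifold $(M,g)$ with an isometric $T$-action is \emph{$T$-conical} of rate $\nu\in(0,1]$ if the complement of a compact invariant domain is equivariantly identified with $(R_0,\infty)\times N$, so that $|\nabla_\infty^j(g-g_\infty)|=O(r^{-\nu-j})$ for all $j\ge0$. A \emph{$T$-conical $G_2$-manifold} is one whose metric is induced by a $T$-invariant torsion-free $G_2$-structure. When $k=1$, we say that $M$ is \emph{circle-invariant ALC}.
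\end{definition}

Extend $r$ to a positive invariant function on $M$. Using $\theta$, we identify invariant tensors on the end with sections over the cone of the tensor bundles of $TC\oplus\ft$. In particular, an invariant form on the end is a collection of forms on the cone. Let $\nabla_C$ and $\Delta_C$ be the Levi-Civita connection and Hodge Laplacian of the cone, acting trivially on $\ft$. The form $d\theta$ is pulled back from $\Sigma$, so it is $O(r^{-2})$. Hence, on invariant tensors and invariant forms respectively,
\begin{equation}\label{eq:compare}
\nabla=\nabla_C+O(r^{-1-\nu}),\qquad
\Delta=\Delta_C+O(r^{-\nu})\nabla_C^2+O(r^{-1-\nu})\nabla_C+O(r^{-2-\nu}),
\end{equation}
where each coefficient gains a factor $r^{-1}$ with each derivative. Similarly, the curvature of $g$ is $O(r^{-2})$.

Fix $\alpha\in(0,1)$. The $C^{j,\alpha}_\lambda$-norm of a section over a region of the cone is the supremum over $R$ of $R^{-\lambda}$ times its scale-invariant $C^{j,\alpha}$-norm on $\{R\le r\le2R\}$. We denote by $C^{j,\alpha}_\lambda$ the Banach space of \emph{$T$-invariant} tensors on $M$, of a given type, which are locally $C^{j,\alpha}$ and have finite norm on the end. We put $C^\infty_\lambda=\bigcap_jC^{j,\alpha}_\lambda$. By \eqref{eq:compare}, $\nabla$ maps $C^{j+1,\alpha}_\lambda$ to $C^{j,\alpha}_{\lambda-1}$, invariant parallel tensors lie in $C^\infty_0$, and the vector field generated by $X\in\ft$ satisfies
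\begin{equation}\label{eq:X}
X\in C^\infty_0,\qquad \nabla X\in C^\infty_{-1-\nu}.
\end{equation}

We will use two standard facts from the theory of Lockhart--McOwen \cite{LM85}. See \cite{Mar02} and \cite[Appendix B]{FHN21a} for the theory in H\"older spaces, and \cite[\S\S3--4]{KL20} for the operator $d+d^*$, for which no logarithmic terms occur. A form on the cone is \emph{homogeneous of rate $\lambda$} if the dilation by $t$ multiplies its part of degree $p$ by $t^{\lambda+p}$, for each $p$.

\begin{theorem}[Lockhart--McOwen]\label{thm:LM}\
\begin{enumerate}[\upshape(i)]
\item There is a discrete set $\mathcal D\subset\R$ such that, for $\delta\notin\mathcal D$, the map $\Delta_C:C^{2,\alpha}_\delta(C)\to C^{0,\alpha}_{\delta-2}(C)$ is an isomorphism on forms over the whole cone.
\item Let $(M,g)$ be as in Definition \ref{def:conical} with $k=0$, let $\lambda\in\R$, and let $\epsilon>0$ be sufficiently small. If $(d+d^*)\gamma=0$ and $|\gamma|=O(r^{\lambda+\epsilon})$, then $\gamma=\gamma_\lambda+O(r^{\lambda-\epsilon})$ on the end, where $\gamma_\lambda$ is a possibly zero form on the cone, homogeneous of rate $\lambda$, with $(d+d_C^*)\gamma_\lambda=0$.
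\end{enumerate}
\end{theorem}

Whenever we work on a $T$-conical $G_2$-manifold, we fix a weight $\delta$ with
\begin{equation}\label{eq:delta}
\max\{1-\nu,\;2-\tfrac m2\}<\delta<1,\qquad \delta\notin\mathcal D .
\end{equation}
This is possible because $m\ge3$. Note that $\delta>0$, that $-1-\nu<\delta-2$, and that $2-m-\delta<\delta-2$.

\section{Steady Laplacian solitons}\label{sec:solitons}

\subsection{Soliton equations}
By \eqref{eq:torsion} and Cartan's formula, a closed $G_2$-structure solves \eqref{eq:soliton} if and only if the $2$-form
\begin{equation}\label{eq:beta}
\beta:=\tau-V\hk\varphi
\end{equation}
is closed. The following consequences are known, cf.\ \cite[\S9]{LW17}, but we include the short proof.

\begin{lemma}\label{lem:basic}
On a steady soliton, $d^*\beta=0$ and $\Div V=\frac13|\tau|^2$. If $dV^\flat=0$, then also $V\hk\tau=0$.
\end{lemma}
\begin{proof}
Since $\tau$ is the $\Omega^2_{14}$-component of $\beta$, we have $3\tau=2\beta-*(\beta\wedge\varphi)$. Both $\tau=d^*\varphi$ and $*(\beta\wedge\varphi)$ are co-closed, so $\beta$ is co-closed. By \eqref{eq:ids}, $\beta\wedge\psi=-3*V^\flat$. The exterior derivative of the left-hand side is $-\beta\wedge*\tau=-|\tau|^2\mathrm{vol}$, which gives the divergence. Finally, $V\hk\varphi=\tau-\beta$ is co-closed, so $0=d(V^\flat\wedge\psi)=dV^\flat\wedge\psi+V^\flat\wedge*\tau$. If $dV^\flat=0$, this says that $V\hk\tau=0$.
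\end{proof}

Now let $\varphi$ be torsion-free, and use it to define $*$, $d^*$, $\nabla$ and the decomposition \eqref{eq:J}. For a $3$-form $\sigma$, define a vector field $V(\sigma)$, depending linearly on $\nabla\sigma$, by
\begin{equation}\label{eq:V}
V(\sigma)\hk\varphi=-\tfrac73\nabla f\hk\varphi-6\pi_7d\xi .
\end{equation}
This plays the role of the DeTurck vector field of Bryant--Xu \cite{BX11}, and the next lemma is a form of their linearisation.

\begin{lemma}\label{lem:linear}
Let $\sigma$ be a closed $3$-form which is pointwise small, and let $\tau(\sigma)$ be the torsion of $\varphi+\sigma$. Then
\begin{align}
\tau(\sigma)&=d^*J\sigma+A_0(\sigma)\nabla\sigma,\label{eq:tau}\\
\beta(\sigma)&:=\tau(\sigma)-V(\sigma)\hk(\varphi+\sigma)=-d^*\sigma+2d\xi+A(\sigma)\nabla\sigma,\label{eq:betasigma}
\end{align}
where $A_0$ and $A$ are universal $G_2$-equivariant real-analytic functions vanishing at $\sigma=0$.
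\end{lemma}
\begin{proof}
We have $\tau(\sigma)=-*_{\varphi+\sigma}d\Theta(\varphi+\sigma)$. As $\varphi$ is parallel, $d\Theta(\varphi+\sigma)=\sum_ie^i\wedge D\Theta_{\varphi+\sigma}(\nabla_{e_i}\sigma)$ in an orthonormal frame. So $\tau(\sigma)$ is linear in $\nabla\sigma$, with coefficients analytic in $\sigma$. Setting $\sigma=0$ in the coefficients gives $-*d*J\sigma=d^*J\sigma$, which proves \eqref{eq:tau}. Next,
\begin{equation}\label{eq:codiff}
d^*(f\varphi)=-*(df\wedge\psi)=-\nabla f\hk\varphi,\qquad d^*{*}(\xi\wedge\varphi)=-*(d\xi\wedge\varphi)=d\xi-3\pi_7d\xi .
\end{equation}
Since $J\sigma=-\sigma+\frac73f\varphi+2*(\xi\wedge\varphi)$, this gives $d^*J\sigma=-d^*\sigma+2d\xi+V(\sigma)\hk\varphi$. Hence \eqref{eq:betasigma} holds with $A(\sigma)\nabla\sigma=A_0(\sigma)\nabla\sigma-V(\sigma)\hk\sigma$.
\end{proof}

Write $Q(\sigma)=A(\sigma)\nabla\sigma$. By \eqref{eq:betasigma}, the pair $(\varphi+\sigma,V(\sigma))$ is a steady soliton as soon as
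\begin{equation}\label{eq:reduced}
d\sigma=0,\qquad d\big(d^*\sigma-Q(\sigma)\big)=0 .
\end{equation}
In contrast with the deformation theory of torsion-free structures, there is no need to show afterwards that $V(\sigma)$ vanishes.

\subsection{Perturbing torsion-free solutions}
Our general existence result is the following.

\begin{theorem}\label{thm:main}
Let $(M,\varphi)$ be a $T$-conical $G_2$-manifold, and let $\delta$ satisfy \eqref{eq:delta}. Let $\cP$ be a finite-dimensional normed space of $3$-forms $\rho\in C^\infty_0$ satisfying
\begin{equation}\label{eq:rho}
d\rho=0,\qquad dd^*\rho=0,\qquad \nabla\rho\in C^\infty_{\delta-2}.
\end{equation}
Then there is a smooth map $\rho\mapsto\eta_\rho$ from a neighbourhood of $0\in\cP$ to the $2$-forms in $C^{2,\alpha}_\delta$, with $\|\eta_\rho\|_{C^{j,\alpha}_\delta}\le C_j\|\rho\|^2$ for all $j$, such that
\[
\varphi_\rho=\varphi+\rho+d\eta_\rho,\qquad V_\rho=V(\rho+d\eta_\rho)
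\]
is a steady Laplacian soliton. Its metric is uniformly equivalent to $g$, and so complete. Moreover $V_\rho\in C^\infty_{\delta-2}$, and the torsion satisfies
\begin{equation}\label{eq:taurho}
\tau_\rho=d^*J\rho+O(\|\rho\|^2)\qquad\text{in }C^{j,\alpha}_{\delta-2}\text{ for all }j .
\end{equation}
\end{theorem}

The rest of this section is organised as follows.
\begin{itemize}
\item We deduce Theorem \ref{thm:main} from a linear statement, Proposition \ref{prop:green}. The Laplacian on $2$-forms may have a cokernel, but this is represented by closed forms, which \eqref{eq:reduced} does not see.
\item In \S\ref{sec:killing}, we solve \eqref{eq:rho} using Killing fields, and prove Theorem \ref{thm:A}.
\item In \S\ref{sec:cohom}, we solve \eqref{eq:rho} using cohomology classes, and prove Theorem \ref{thm:B}.
\end{itemize}
The proof of the linear statement is postponed to \S\ref{sec:green}.

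\begin{proposition}\label{prop:green}
There are a finite-dimensional space $\cK\subset C^\infty_{2-m-\delta}$ of closed $2$-forms, and a bounded linear map $G:C^{0,\alpha}_{\delta-2}\to C^{2,\alpha}_\delta$ on $2$-forms, such that $\gamma-\Delta G\gamma\in\cK$ for all $\gamma$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $(\rho,\eta)\in\cP\times C^{2,\alpha}_\delta$, put $\sigma=\rho+d\eta$. Since $\delta<1$, both $\sigma\in C^{1,\alpha}_0$ and $\nabla\sigma\in C^{0,\alpha}_{\delta-2}$ are bounded linear functions of $(\rho,\eta)$. Multiplication $C^{0,\alpha}_0\times C^{0,\alpha}_\lambda\to C^{0,\alpha}_\lambda$ is bounded and $A$ is analytic. So $(\rho,\eta)\mapsto Q(\sigma)\in C^{0,\alpha}_{\delta-2}$ is smooth near the origin, where it vanishes together with its derivative. By the implicit function theorem, the equation
\begin{equation}\label{eq:fixed}
\eta=G\,Q(\rho+d\eta)
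\end{equation}
has a unique small solution $\eta=\eta_\rho$ for small $\rho$. It depends smoothly on $\rho$, and has norm $O(\|\rho\|^2)$.

By Proposition \ref{prop:green}, $\Delta\eta=Q(\sigma)-\kappa$ for some $\kappa\in\cK$. Since $\cK\subset C^\infty_{\delta-2}$ is finite-dimensional, $\kappa=O(\|\rho\|^2)$ in every $C^{j,\alpha}_{\delta-2}$. We rewrite the equation as
\[
\Delta\eta-A(\sigma)\nabla d\eta=A(\sigma)\nabla\rho-\kappa .
\]
For small $\rho$, the left-hand side is a uniformly elliptic operator applied to $\eta$. Suppose that $\eta=O(\|\rho\|^2)$ in $C^{j,\alpha}_\delta$ for some $j\ge2$. Then $A(\sigma)=O(\|\rho\|)$ in $C^{j-1,\alpha}_0$, and the right-hand side is $O(\|\rho\|^2)$ in $C^{j-1,\alpha}_{\delta-2}$. Interior Schauder theory, applied on a compact part of $M$ and on rescaled annuli in the cone, then gives $\eta=O(\|\rho\|^2)$ in $C^{j+1,\alpha}_\delta$. By induction this holds for all $j$.

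Finally, $\sigma$ is closed, and
\[
d\big(d^*\sigma-Q(\sigma)\big)=dd^*\rho+d\big(\Delta\eta-Q(\sigma)\big)=-d\kappa=0 .
\]
So \eqref{eq:reduced} holds. The metrics are uniformly equivalent because $\sigma$ is uniformly small, and the remaining claims follow from \eqref{eq:V} and \eqref{eq:tau}.
\end{proof}

\begin{remark}\label{rem:equiv}
Suppose that a compact group $\Gamma$ of automorphisms of $(M,\varphi)$ normalises $T$, acts on the end by isometries of $g_\infty$ preserving $r$, and fixes each element of $\cP$. The space $\cK$ constructed in \S\ref{sec:green} is $\Gamma$-invariant, so we may replace $G$ by its average over $\Gamma$. By uniqueness in \eqref{eq:fixed}, the solitons $(\varphi_\rho,V_\rho)$ are then $\Gamma$-invariant.
\end{remark}

\subsection{Solitons from Killing fields}\label{sec:killing}

\begin{proposition}\label{prop:killing}
Let $(M,\varphi)$ be a $T$-conical $G_2$-manifold, and let $X\in\ft$ generate a vector field which is not parallel. Then $\rho=*(X^\flat\wedge\varphi)$ satisfies \eqref{eq:rho}. The solitons $\varphi_s:=\varphi_{s\rho}$ have torsion $\tau_s=s\,dX^\flat+O(s^2)$, so they are non-trivial for small $s\ne0$. Their metrics $g_s$ are $T$-conical, with the same cone as $g$.
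\end{proposition}
\begin{proof}
By \eqref{eq:ids}, $d\rho=-\Lie_X\psi=0$. Since $\Lie_X\varphi=0$ and $\nabla\varphi=0$, the endomorphism $\nabla X$ annihilates $\varphi$. This gives the well-known fact that $dX^\flat\in\Omega^2_{14}$. By \eqref{eq:J} and \eqref{eq:codiff}, it follows that
\[
d^*J\rho=d^*\rho=dX^\flat,
\]
which is closed and non-zero. The bounds on $\rho$ and $\nabla\rho$ follow from \eqref{eq:X} and \eqref{eq:delta}. So Theorem \ref{thm:main} applies, and \eqref{eq:taurho} gives the torsion.

As $\rho$ does not decay, we must compute its effect on the metric. At a point where $X\neq0$, let $e=X^\flat/|X|$, and let $(\omega,\Omega)$ be the $\SU(3)$-structure on $X^\perp$ for which $\varphi=e\wedge\omega+\mathrm{Re}\,\Omega$ and $\psi=\frac12\omega^2-e\wedge\mathrm{Im}\,\Omega$. Then $\rho=|X|\,\mathrm{Im}\,\Omega$. With $H=1+s^2|X|^2$, we can write
\[
\varphi+s\rho=(H^{-1/3}e)\wedge(H^{1/3}\omega)+\mathrm{Re}\big((1-is|X|)\Omega\big),
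\]
and $\big(H^{1/3}\omega,(1-is|X|)\Omega\big)$ is again a normalised $\SU(3)$-structure. So the metric of $\varphi+s\rho$ is
\[
H^{1/3}g-s^2H^{-2/3}X^\flat\otimes X^\flat .
\]
On the end, $H$ converges to a constant $H_\infty$, and $X^\flat$ converges to $\langle X,\theta\rangle$, with errors in $C^\infty_{-\nu}$. Adding $d\eta_{s\rho}$ changes the metric by an element of $C^\infty_{\delta-1}$. Hence $g_s$ is $T$-conical of rate $1-\delta$, with radial coordinate $H_\infty^{1/6}r$, the same $(\Sigma,g_\Sigma,\theta)$, and a new inner product on $\ft$.
\end{proof}

The next proposition completes the proof of Theorem \ref{thm:A}. It makes no assumption on the symmetry or the growth of a potential.

\begin{proposition}
Suppose in addition that $k=1$ and that $g$ has holonomy $G_2$. Then for small $s\ne0$, there is no vector field $W$ whose $g_s$-dual is closed and which satisfies $\Delta_{\varphi_s}\varphi_s=\Lie_W\varphi_s$.
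\end{proposition}
\begin{proof}
Suppose that such fields $W_n$ exist for a sequence of non-zero $s_n\to0$, and let $\nabla^n$ be the Levi-Civita connection of $g_{s_n}$. As the dual of $W_n$ is closed, $\nabla^nW_n$ is dual to $\frac12\Lie_{W_n}g_{s_n}$. The tensor $\Lie_{W_n}g_{s_n}$ is the image of $\Lie_{W_n}\varphi_{s_n}=d\tau_{s_n}$ under the derivative of the pointwise map $\varphi\mapsto g$. By \eqref{eq:taurho}, $d\tau_s=O(s^2)$ in $C^1$. So for $Y_n:=s_n^{-2}W_n$, the derivatives $\nabla^nY_n$ are uniformly bounded in $C^1$. Note also that $g_{s_n}\to g$ smoothly.

Fix $p\in M$. If $|Y_n(p)|$ were unbounded, a subsequence of $Y_n/|Y_n(p)|$ would converge in $C^1_{\mathrm{loc}}$ to a non-zero $g$-parallel vector field, contradicting the holonomy assumption. So a subsequence of $Y_n$ converges in $C^1_{\mathrm{loc}}$ to a vector field $Y$. Applying Lemma \ref{lem:basic} to $(\varphi_{s_n},W_n)$ and passing to the limit, we obtain
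\[
\Div Y=\tfrac13|dX^\flat|^2,\qquad Y\hk dX^\flat=0 .
\]
Since $X\hk dX^\flat=-d|X|^2$, the second equation shows that $Y$ is tangent to the level sets of $|X|^2$.

By the Bochner formula, $-\Delta|X|^2=2|\nabla X|^2$, so $|X|^2$ is subharmonic and non-constant. It tends to a constant $\ell^2$ at infinity, so $|X|^2<\ell^2$ everywhere. The sets $\{|X|^2\le c\}$, for regular values $c<\ell^2$, are therefore compact and exhaust $M$. The divergence theorem on these sets gives $dX^\flat=0$, so $X$ is parallel. This is a contradiction.
\end{proof}

\begin{remark}
Proposition \ref{prop:killing} also applies with $k=4$ to the product of a flat $3$-torus and Taub--NUT, taking $X$ to be the tri-holomorphic Killing field. On the universal cover, this gives non-trivial complete steady solitons on $\R^7$ with bounded curvature and polynomial volume growth.
\end{remark}

\subsection{Solitons from cohomology at infinity}\label{sec:cohom}
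The linear problem solved next is analogous to the first step in the constructions of collapsed special holonomy metrics in \cite{FHN21a,Fos21}.

\begin{proposition}\label{prop:cohom}
Let $(M,\varphi)$ be a $T$-conical $G_2$-manifold with $m\ge4$. Let $c$ be a smooth closed invariant $2$-form on $M$, which is pulled back from $\Sigma$ for large $r$. Then $\rho_c:=-dGc$ lies in $C^\infty_{\delta-1}\cap\Omega^3_{27}$ and satisfies \eqref{eq:rho}. The closed $2$-form $d^*J\rho_c=-d^*\rho_c$ has the same class as $c$ in $H^2(N)$.
\end{proposition}
\begin{proof}
We have $c\in C^\infty_{-2}\subset C^\infty_{\delta-2}$. Put $\zeta=Gc$, so that $\Delta\zeta=c-\kappa$ for some $\kappa\in\cK$. By elliptic regularity $\zeta\in C^\infty_\delta$, so $\rho_c\in C^\infty_{\delta-1}$. Since $dd^*\rho_c=-d\Delta\zeta=0$, the conditions \eqref{eq:rho} hold.

In particular $\Delta\rho_c=0$, so the components $f$ and $\xi$ of $\rho_c$ are harmonic. As $g$ is Ricci-flat, $f^2$ and $|\xi|^2$ are subharmonic. They tend to zero at infinity, so they vanish. Thus $J\rho_c=-\rho_c$, and
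\[
d^*J\rho_c=d^*d\zeta=c-\kappa-dd^*\zeta .
\]
The integral of $\kappa$ over a fixed $2$-cycle in $\{R\}\times N$ is independent of $R$, and is $O(R^{4-m-\delta})$. It therefore vanishes, so $\kappa$ is exact on $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $(\omega,\Omega)$ be the Calabi--Yau structure of $B$. Then $M=S^1\times B$, with $\varphi=dt\wedge\omega+\mathrm{Re}\,\Omega$, is $T$-conical for $T=S^1$ and $N=S^1\times\Sigma$. Choose a class in $H^2(B)$ which is non-zero on $\Sigma$. It has a representative $c$ which is pulled back from $\Sigma$ for large $r$, and $c$ is not exact on $N$. So $d^*J\rho_c\ne0$ by Proposition \ref{prop:cohom}, and the solitons $\varphi_{s\rho_c}$ of Theorem \ref{thm:main} are non-trivial for small $s\ne0$. They differ from $\varphi$ by elements of $C^\infty_{\delta-1}$, so they have bounded curvature. We lift them to $\R\times B$.

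Now let $B=K_{\CP^1\times\CP^1}$ with Calabi's $\SU(2)^2$-invariant metric, and let $c$ be the pull-back of the difference of the two Fubini--Study forms. The map $(z,w)\mapsto(\bar w,\bar z)$ lifts to an anti-holomorphic isometric involution $j$ of $B$, with $j^*c=c$ and $j^*\omega=-\omega$. After composing with a rotation of the fibres, we may assume that $j^*\Omega=\bar\Omega$. Then $\iota(t,x)=(-t,j(x))$ preserves $\varphi$. Let $\Gamma$ be the compact group generated by $T$, $\SU(2)^2$ and $\iota$, and average $G$ over $\Gamma$. Then $\rho_c$ is $\Gamma$-invariant, and so is the soliton, by Remark \ref{rem:equiv}.

Away from the zero section, the stabiliser of a point in $\SU(2)^2$ rotates the tangent planes of both factors $\CP^1$. So a $1$-form invariant under $T\times\SU(2)^2$ is a combination of $dr$, $I\,dr$ and $dt$, with coefficients depending only on $r$. Here $r$ is the cone radius and $I$ is the complex structure. The involution $\iota$ reverses the signs of $I\,dr$ and $dt$. Hence the dual of the soliton vector field, with respect to the soliton metric, has the form $v(r)\,dr$. It is therefore closed, and it is exact because $\R\times B$ is simply connected.
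\end{proof}

\begin{remark}\label{rem:small}
If $B$ is a small resolution of a Calabi--Yau cone, then $H^2_c(B)\cong H_4(B)=0$, so $H^2(B)\to H^2(\Sigma)$ is injective. The infinite family of AC small resolutions used in \cite{FHN21a}, which has unbounded $b_2$, therefore satisfies the hypothesis of Theorem \ref{thm:B}. In all cases, $\R\times B$ is Ricci-flat with Euclidean volume growth. By Bishop--Gromov and the uniform equivalence of the metrics, every ball of radius $R$ in the soliton has volume comparable to $R^7$.
\end{remark}

\subsection{Inverting the Laplacian modulo closed forms}\label{sec:green}
It remains to prove Proposition \ref{prop:green}. A Fredholm theory for ALC manifolds is developed in \cite{FHN26}. Since we only need invariant forms, we argue directly from Theorem \ref{thm:LM}(i).

\begin{proof}[Proof of Proposition \ref{prop:green}]
We first construct a parametrix. Let $\chi$ be a smooth function which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and put $\chi_R=\chi(r/R)$. By \eqref{eq:compare}, the operator
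\[
L=\Delta_C+\chi_R(\Delta-\Delta_C):C^{2,\alpha}_\delta(C)\to C^{0,\alpha}_{\delta-2}(C)
\]
is within $O(R^{-\nu})$ of $\Delta_C$. We fix $R$ so large that it is invertible. Given $\gamma\in C^{0,\alpha}_{\delta-2}$, let $u_1=L^{-1}(\chi_{4R}\gamma)$. Let $u_0$ be the solution of $(\Delta+1)u_0=(1-\chi_{4R})\gamma$ on $\{r\le32R\}\subset M$ with all components vanishing on the boundary. This Dirichlet problem is uniquely solvable, so $u_0$ is invariant. Then
\[
P\gamma=(1-\chi_{8R})u_0+\chi_{2R}u_1
\]
defines a bounded map $P:C^{0,\alpha}_{\delta-2}\to C^{2,\alpha}_\delta$. It satisfies $\Delta P=1-E$, where
\[
E\gamma=(1-\chi_{8R})u_0+[\Delta,\chi_{8R}]u_0-[\Delta,\chi_{2R}]u_1 .
\]
The operator $E$ maps boundedly into the $C^{1,\alpha}$ forms supported in $\{r\le16R\}$, so it is compact on $C^{0,\alpha}_{\delta-2}$. The range $\mathcal R=\Delta(C^{2,\alpha}_\delta)$ contains that of $1-E$, and is therefore closed and of finite codimension.

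Let $l$ be a bounded linear functional on $C^{0,\alpha}_{\delta-2}$ which vanishes on $\mathcal R$. Composing $l$ with averaging over $T$ gives a distribution on $M$ annihilated by $\Delta$. So there is a smooth invariant $2$-form $\kappa_l$ with $\Delta\kappa_l=0$, such that $l(\gamma)=\int_M\langle\kappa_l,\gamma\rangle$ for all smooth invariant $\gamma$ of compact support.

If $\gamma$ is supported in $\{S<r<8S\}$, and has scale-invariant $C^{0,\alpha}$-norm at most one, then $|l(\gamma)|\le\mathrm{const}\cdot S^{2-\delta}$. This region has volume comparable to $S^m$. After rescaling it to a fixed annulus in the cone, $\kappa_l$ is therefore $O(S^{2-m-\delta})$ in a fixed negative Sobolev norm. Interior elliptic estimates are uniform in $S$ by \eqref{eq:compare}, and give $\kappa_l\in C^\infty_{2-m-\delta}$. Integrating $\langle\Delta\kappa_l,\kappa_l\rangle=0$ by parts, we find that
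\[
\int_{r\le S}|d\kappa_l|^2+|d^*\kappa_l|^2=O\big(S^{m-1}\,S^{2-m-\delta}\,S^{1-m-\delta}\big)=O(S^{2-m-2\delta}).
\]
Letting $S\to\infty$ shows that $\kappa_l$ is closed. Let $\cK$ be the space of all the forms $\kappa_l$.

We claim that $C^{0,\alpha}_{\delta-2}=\mathcal R\oplus\cK$. For any $\gamma$ we have $l(\gamma)=l(E\gamma)$, and $E\gamma$ is a limit in $C^{0,\alpha}_{\delta-2}$ of smooth invariant forms of compact support. So $l\mapsto\kappa_l$ is injective, and $\dim\cK$ is the codimension of $\mathcal R$. Since $2-m-\delta<\delta-2$, the forms $(1-\chi_S)\kappa_l$ converge to $\kappa_l$ in $C^{0,\alpha}_{\delta-2}$ as $S\to\infty$. Hence $l(\kappa_l)=\int_M|\kappa_l|^2$, so $\cK\cap\mathcal R=0$. This proves the claim.

Finally, the Fredholm operator $1-E$ has a bounded right inverse on its range. On that range, we define $G$ as this right inverse followed by $P$. On a basis of a finite-dimensional complement, we use the claim to choose $G\gamma$ with $\gamma-\Delta G\gamma\in\cK$.
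\end{proof}

\section{Conical ends: the charge at infinity}\label{sec:AC}

In this section $T$ is trivial, and the cone $C$ carries a torsion-free $G_2$-structure $\varphi_C$ which is homogeneous of rate $0$ and induces the cone metric. The link $\Sigma$ is then a nearly K\"ahler $6$-manifold, with $\mathrm{Ric}=5g_\Sigma$. A $G_2$-structure $\varphi$ on $M$ is \emph{asymptotic to $\varphi_C$} if the complement of a compact domain is identified with $(R_0,\infty)\times\Sigma$, so that $|\nabla_C^j(\varphi-\varphi_C)|=O(r^{-\nu-j})$ for some $\nu\in(0,1]$ and all $j$.

\begin{definition}\label{def:AC}
A steady soliton $(\varphi,V)$ is \emph{AC} if $\varphi$ is asymptotic to such a cone and $|V|=O(r^{-\epsilon})$ for some $\epsilon>0$. Its \emph{charge} $q\in H^2(\Sigma)$ is the restriction to the end of the class of the closed form $\beta$ in \eqref{eq:beta}.
\end{definition}

The condition on $V$ can be weakened considerably, see Remark \ref{rem:V}.

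\subsection{Rigidity}
We need the following standard computation, cf.\ \cite[\S3]{KL20}.

\begin{lemma}\label{lem:cone}
Let $\beta_\lambda\ne0$ be a closed and co-closed $2$-form on $C$, homogeneous of rate $\lambda\in(-7,0)$. Then $\lambda=-2$, and $\beta_\lambda$ is the pull-back of a harmonic form on $\Sigma$. Moreover $\beta_\lambda\in\Omega^2_{14}$.
\end{lemma}
\begin{proof}
Write $\beta_\lambda=r^{\lambda+1}dr\wedge a+r^{\lambda+2}b$, with $a\in\Omega^1(\Sigma)$ and $b\in\Omega^2(\Sigma)$. The equations become
\[
da=(\lambda+2)b,\qquad db=0,\qquad d^*a=0,\qquad d^*b=(\lambda+5)a .
\]
So $\|da\|^2=(\lambda+2)(\lambda+5)\|a\|^2$ in $L^2(\Sigma)$. On the other hand, the Bochner formula gives
\[
\|da\|^2=\|\nabla a\|^2+5\|a\|^2\ge\tfrac12\|da\|^2+5\|a\|^2,
\]
so that $\|da\|^2\ge10\|a\|^2$. Since $(\lambda+2)(\lambda+5)-10=\lambda(\lambda+7)<0$, we must have $a=0$. Thus $\lambda=-2$ and $b$ is harmonic.

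Now write $\pi_7\beta_\lambda=Y\hk\varphi_C$. Then $Y^\flat$ is harmonic, so $|Y|^2=r^{-4}w$ is subharmonic, where $w\geq0$ is a function on $\Sigma$. This says that $-4w-\Delta_\Sigma w\ge0$. Integrating over $\Sigma$ gives $w=0$.
\end{proof}

Part (i) of Theorem \ref{thm:C} is contained in the following more precise statement.

\begin{theorem}\label{thm:rigid}
Let $(M,\varphi,V)$ be an AC steady soliton with charge $q$. If $q=0$, then $\tau=0$. If $q\ne0$, then $\tau=b+O(r^{-2-\epsilon})$ for some $\epsilon>0$, where $b$ is the harmonic representative of $q$ on $\Sigma$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:basic}, $\beta$ is closed and co-closed for the metric of the soliton. Let
\[
\lambda=\inf\{\mu\in\R:|\beta|=O(r^\mu)\}\ \geq-\infty .
\]
Since $|\tau|=O(r^{-1-\nu})$ and $V$ decays polynomially, we have $\lambda<0$.

Suppose first that $\lambda>-7$. By Theorem \ref{thm:LM}(ii), $\beta=\beta_\lambda+O(r^{\lambda-\epsilon})$, and $\beta_\lambda\ne0$ by the definition of $\lambda$. The parts of $\beta_\lambda$ of degree other than two are both homogeneous of rate $\lambda$ and $O(r^{\lambda-\epsilon})$, so they vanish. Hence $\beta_\lambda$ is a closed and co-closed $2$-form on the cone. By Lemma \ref{lem:cone},
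\[
\beta=b+O(r^{-2-\epsilon})
\]
for a non-zero harmonic form $b$ on $\Sigma$. Integrating over $2$-cycles in $\{R\}\times\Sigma$ and letting $R\to\infty$ gives $q=[b]\ne0$. Since $b$ is of type $14$ for $\varphi_C$, we also get $\tau=\pi_{14}\beta=b+O(r^{-2-\epsilon})$, after decreasing $\epsilon$ if necessary.

Suppose instead that $\lambda\le-7$. Then $\beta$ is $O(r^{-13/2})$, and hence so is $V$. The periods of $\beta$ on the end vanish, so $q=0$. By Lemma \ref{lem:basic} and the divergence theorem,
\[
\int_{r\le R}|\tau|^2=3\int_{r\le R}\Div V=O(R^{6-13/2})\longrightarrow0 .
\]
Hence $\tau=0$.
\end{proof}

\begin{corollary}\label{cor:links}
The charge of an AC steady soliton satisfies $q^3=0$ in $H^6(\Sigma)$. In particular, if $b_2(\Sigma)=0$, or if $\Sigma$ is diffeomorphic to $\CP^3$, then the soliton is torsion-free.
\end{corollary}
\begin{proof}
The closed form $\beta^3$ is defined on all of $M$, so its integral over $\{R\}\times\Sigma$ vanishes by Stokes' theorem. In both of the cases listed, this forces $q=0$.
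\end{proof}

The corollary covers the homogeneous nearly K\"ahler structures on $S^6$, $S^3\times S^3$ and $\CP^3$, the free finite quotients of $S^3\times S^3$, and the inhomogeneous structures of \cite{FH17}. The remaining homogeneous link is the flag manifold $\SU(3)/T^2$, which is the link of the solitons in \cite{HN21}.

\begin{remark}\label{rem:V}
If $\Sigma$ is not the round sphere, it is enough to assume that $|V|=O(r^{1-\epsilon})$ in Definition \ref{def:AC}. Indeed, we then have $\lambda<1$ in the proof of Theorem \ref{thm:rigid}. Suppose that $\lambda\ge0$. As $\tau$ decays, $\beta_\lambda=Y\hk\varphi_C$ for a vector field $Y=r^\lambda u\,\partial_r+r^{\lambda-1}Z$, where $u$ is a function and $Z$ is a vector field on $\Sigma$. Since $\beta_\lambda$ is closed, $Y$ preserves $\varphi_C$ and is a Killing field. This means that
\[
\lambda u=0,\qquad (1-\lambda)Z=\nabla u,\qquad \Lie_Zg_\Sigma=-2u\,g_\Sigma .
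\]
Since $Y\ne0$, we get $u\ne0$, $\lambda=0$ and $\nabla^2u=-u\,g_\Sigma$. By Obata's theorem \cite{Oba62}, $\Sigma$ is then the round sphere. So $\lambda<0$, and $V$ decays polynomially after all.

For a gradient soliton, $\nabla V$ is determined linearly by $d\tau=O(r^{-2-\nu})$, so $V$ is bounded. Thus no condition on $V$ is needed for gradient solitons asymptotic to a non-flat cone. Our argument does not cover soliton fields of linear growth.
\end{remark}

\subsection{Prescribing the charge}

\begin{proof}[Proof of Theorem \ref{thm:C}(ii)]
Let $\mathcal I$ be the image of $H^2(M)\to H^2(\Sigma)$. Every charge lies in $\mathcal I$, because $\beta$ is closed on all of $M$.

For the converse, let $\varphi$ be torsion-free and asymptotic to $\varphi_C$. Choose a space of closed $2$-forms $c$ on $M$, pulled back from $\Sigma$ for large $r$, which maps isomorphically onto $\mathcal I$. Let $\cP$ be the space of the corresponding forms $\rho_c$. By Proposition \ref{prop:cohom}, the map $\rho\mapsto[-d^*\rho]|_\Sigma$ is an isomorphism $\cP\to\mathcal I$.

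The solitons of Theorem \ref{thm:main} satisfy $\varphi_\rho-\varphi\in C^\infty_{\delta-1}$ and $V_\rho\in C^\infty_{\delta-2}$, so they are AC with cone $\varphi_C$. Their charge $q(\rho)\in\mathcal I$ is given by the periods of $\beta(\rho+d\eta_\rho)$ over fixed $2$-cycles, so it depends smoothly on $\rho$. Since $\rho\in\Omega^3_{27}$, equation \eqref{eq:betasigma} gives
\[
q(\rho)=[-d^*\rho]|_\Sigma+O(\|\rho\|^2).
\]
By the inverse function theorem, the charges $q(\rho)$ fill a neighbourhood of $0\in\mathcal I$.

Finally, if $(\varphi',V')$ is an AC steady soliton with charge $q$, and $t>0$, then $(t^3\varphi',t^{-2}V')$ is a steady soliton with charge $tq$. After rescaling $r$, it is asymptotic to the same cone. So every class in $\mathcal I$ occurs.
\end{proof}

\end{document}
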